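\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newcommand\A{\mathbb{A}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\BB{\mathcal{B}}
\newcommand\FF{\mathcal{F}}
\newcommand\KK{\mathcal{K}}
\newcommand\OO{\mathcal{O}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Nm{\mathrm{N}}
\newcommand\HS{\mathrm{HS}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fb{\mathfrak{b}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fn{\mathfrak{n}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fr{\mathfrak{r}}
\newcommand\e{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sym}{sym}
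\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\begin{document}

\title[Density Theorems for Arbitrary Congruence Subgroups]{Density Theorems for Exceptional Eigenvalues for Arbitrary Congruence Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11F72 (primary); 11F30, 11L05 (secondary)}

\begin{abstract}
We prove density theorems for exceptional Hecke and Laplacian eigenvalues with exponent $4$ for $\Gamma_0(q)$ with any nebentypus and for $\Gamma_1(q)$ with any $q$, and with exponent $8/3$ for every congruence subgroup and every congruence character. The results hold over all number fields, and they improve and extend theorems of Humphries. Close to the Kim--Sarnak bound, we go beyond the exponent $4$ for the number of distinct exceptional eigenvalues.
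\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a congruence subgroup of $\SL_2(\Z)$ of index $V$, let $\chi$ be a congruence character of $\Gamma$, and let $q$ be the least positive integer with $\Gamma(q) \subset \ker \chi$. For $\kappa \in \{0,1\}$, let $\BB_{\kappa}(\Gamma,\chi)$ be an orthonormal basis of the Maa\ss{} cusp forms of weight $\kappa$ and character $\chi$ on $\Gamma$; we omit $\chi$ when it is trivial. We take each $f$ in this basis to be an eigenfunction of the Laplacian, with eigenvalue $1/4 + t_f^2$, and of $T_p T_p^{\ast}$ for each prime $p \nmid q$, with eigenvalue $|\lambda_f(p)|^2$. For general $\Gamma$ the Hecke operator $T_p$ need not preserve this space, but $T_p T_p^{\ast}$ does, as it comes from the Hecke algebra of $\SL_2(\Q_p)$.

The conjectures of Selberg and Ramanujan predict that $t_f$ is real and $|\lambda_f(p)| \leq 2$. Kim and Sarnak \cite[Appendix 2]{Kim} proved that $|\Im t_f| \leq 7/64$ and $|\lambda_f(p)| \leq p^{7/64} + p^{-7/64}$. A density theorem with exponent $A$ says that the proportion of forms violating one of the conjectures by at least $\theta$ is $O(V^{-A\theta + \e})$.

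\subsection{Results}

Put
\[A = \begin{dcases*}
4 & if $\Gamma = \Gamma_0(q)$ and $\chi$ is any Dirichlet character modulo $q$, \\
4 & if $\Gamma = \Gamma_1(q)$ and $\chi$ is trivial, \\
8/3 & for every other pair $(\Gamma,\chi)$.
\end{dcases*}\]

\begin{theorem}\label{Heckethm}
For any prime $p \nmid q$, any $T \geq 1$, and any $\theta \in (0,1/2)$,
\begin{multline*}
\#\left\{f \in \BB_{\kappa}(\Gamma,\chi) : |t_f| \leq T, \ |\lambda_f(p)| \geq p^{\theta} + p^{-\theta}\right\} \\
\ll_{\e} p^{2\theta} \, V^{1 - A\theta + \e} \left(T^2\right)^{1 - 4\theta + \e}.
\end{multline*}
\end{theorem}

\begin{theorem}\label{Laplacethm}
For any $\theta \in (0,1/2)$,
\[\#\left\{f \in \BB_0(\Gamma,\chi) : |\Im t_f| \geq \theta\right\} \ll_{\e} V^{1 - A\theta + \e}.\]
\end{theorem}

Results of this kind with exponent $2$ go back to Huxley \cite{Hux} and Sarnak \cite{Sar}. The exponent $4$ was obtained by Iwaniec \cite{Iwa} for Laplacian eigenvalues on $\Gamma_0(q)$ with trivial character, and by Blomer, Buttcane, and Raulf \cite{BBR} for Hecke eigenvalues on $\SL_2(\Z)$. The closest work is that of Humphries \cite{Hum}, on which we improve in four ways.
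\begin{itemize}
\item For $\Gamma_1(q)$, the exponent in \cite{Hum} is $3$, and $4$ when $q$ is squarefree. We obtain $4$ for all $q$, as anticipated at the end of that paper.
\item For $\Gamma_0(q)$, the bounds in \cite{Hum} carry an extra factor depending on the conductor of $\chi$, and the uniform exponent deduced there is $14/5$. We remove this factor.
\item The exponent $8/3$ is proved in \cite{Hum} for $\Gamma(q)$; see \cite{ABN} for the extension to $\SL_n$. We obtain it for all $(\Gamma,\chi)$.
\item For the condition $|\lambda_f(p)| \geq \alpha_p = p^{\theta} + p^{-\theta}$, the saving in \cite{Hum} is governed by $\log(\alpha_p/2)/\log p$, which is strictly smaller than $\theta$. The parameter $\theta$ appears in the work of Blomer \cite{Blo} on $\Gamma_0(q)$ with $q$ prime.
\end{itemize}
The theorems in \cite{Hum} allow conditions at several places, and save a convex combination of the corresponding parameters. This never exceeds the largest parameter, so those statements follow from ours.

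We deduce both theorems from a result over a number field $F$, of degree $\nu$ and with ring of integers $\OO$. Let $\FF$ be a set of representatives for the non-dihedral unitary cuspidal representations of $\GL_2(\A_F)$ modulo twisting by Hecke characters. Dihedral representations are tempered everywhere and so play no role. If $\pi_v$ is tempered, put $\theta_v(\pi) = 0$. Otherwise $\pi_v = \omega |\cdot|_v^{\theta} \boxplus \omega |\cdot|_v^{-\theta}$ with $\omega$ unitary and $\theta > 0$, and we put $\theta_v(\pi) = \theta$. By \cite{Kim,BB},
\begin{equation}\label{KimSarnak}
\theta_v(\pi) \leq 7/64.
\end{equation}
Let $\FF(T)$ consist of those $\pi \in \FF$ whose archimedean components all have size at most $T$. Here the size of a discrete series is its weight. The size of $\omega_1 \boxplus \omega_2$ is $|t|$ if $v$ is real and $\omega_1/\omega_2 = \sgn^{\kappa} |\cdot|^{2it}$, and it is $|m| + |t|$ if $v$ is complex and $(\omega_1/\omega_2)(z) = (z/|z|)^m |z|_v^{2it}$.

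For a finite-dimensional representation $\rho$ of $\SL_2(\OO/\fq)$, define
\[m_{\rho}(\pi) = \dim \Hom_{\SL_2(\widehat{\OO})}(\rho, \pi_{\mathrm{fin}}).\]
We set $\nu_v = [F_v : \R]$ and $\Nm v = 1$ for archimedean $v$, and $\nu_v = 0$ for finite $v$.

\begin{theorem}\label{fieldthm}
Let $\rho$ be a representation of $\SL_2(\OO/\fq)$ of dimension $V$, and let $v \nmid \fq$ be a finite or infinite place. For $T \geq 1$ and $\theta \in (0,1/2)$, the bound
\[\sum_{\substack{\pi \in \FF(T) \\ \theta_v(\pi) \geq \theta}} m_{\rho}(\pi) \ll_{F,\e} (\Nm v)^{2\theta} (T \Nm \fq)^{\e} \, V^{1 - A\theta} \left(T^{2(\nu - \nu_v)}\right)^{1 - 4\theta}\]
holds with
\begin{enumerate}
\item $A = 8/3$ if $\rho$ is induced from any character of any subgroup;
\item $A = 4$ if $\rho$ is induced from any character of the upper triangular subgroup, or if $\rho$ is irreducible;
\item $A = 4$ if $\rho$ is induced from the trivial character of the upper triangular unipotent subgroup.
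\end{enumerate}
\end{theorem}

This covers Hilbert and Bianchi modular groups, and gives the extension to number fields proposed in \cite[Section 1.2]{Hum}. For density theorems with exponent $2$ beyond $\Q$, see \cite{HK,FHMM}.

Return now to $F = \Q$. The forms on $\Gamma(q)$ with $|t_f| \leq T$ fall into about $(qT)^2$ twist classes. We show in \eqref{classes} that $O((qT)^{2 - 8\theta + \e})$ of these classes are exceptional by $\theta$ at a given place, which is again the exponent $4$. This also bounds the number of distinct exceptional eigenvalues, and for that quantity we can do better. Put
\[E(\theta) = \frac{49 - 424\theta}{1 + 24\theta}.\]

\begin{theorem}\label{distinctthm}
Let $5/48 \leq \theta \leq 7/64$. The forms $f \in \BB_0(\Gamma(q))$ with $|\Im t_f| \geq \theta$ have $O_{\e}(q^{E(\theta) + \e})$ distinct Laplacian eigenvalues. For $p \nmid q$ and $T \geq 1$, the forms $f \in \BB_{\kappa}(\Gamma(q))$ with $|t_f| \leq T$ and $|\lambda_f(p)| \geq p^{\theta} + p^{-\theta}$ give $O_{p,\e}((qT)^{E(\theta) + \e})$ distinct pairs $(t_f^2, |\lambda_f(p)|)$.
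\end{theorem}

We have $E(\theta) < 2 - 8\theta$ once $\theta > (29 - 10\sqrt{7})/24 = 0.1059\ldots$. At $\theta = 7/64$, the exponent drops from $9/8$ to $21/29$.

One would like to have $A = 4$ for every congruence subgroup, and we do not prove this. For $\Gamma(q)$ it would give the exponent $6$ for twist classes, whereas the Weil bound leads only to $4$. Nor can we restore multiplicities in Theorem \ref{distinctthm}. Its proof counts symmetric fourth power lifts, and we have no adequate bound for the fibres of this lift; compare \cite{Ram} for the symmetric cube.

\subsection{Idea of Proof}

The usual Kuznetsov formula weights a form by a single Fourier coefficient, which for general $\Gamma$ may vanish. We instead integrate the squared Whittaker function over the diagonal torus at all ramified and archimedean places. The spectral side then carries the exact multiplicity $m_{\rho}(\pi)$. On the geometric side, the ramified part of each Kloosterman sum becomes the average of the character of $\rho$ against an additive character of the trace. This is the transfer between the Kuznetsov formula and the stable trace formula found in Rudnick's thesis and developed locally by Sakellaridis \cite{Sak}, though we apply it at only finitely many places and derive what we need directly. Other Kuznetsov formul\ae{} with general ramified test functions are given in \cite{HPY}.

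The ramified sums need not satisfy the Weil bound, which is the source of the loss for nebentypus in \cite{Hum}. Our main observation is that they always satisfy it in mean square, by the Plancherel formula on $2 \times 2$ matrices, and that this suffices. For $\Gamma_1(q)$ we adapt the twisting argument of \cite{Hum}. When $q$ is not squarefree, forms of small level can have many twists on $\Gamma_1(q)$, but their contribution is acceptable because $7/64 < 1/8$.

Theorem \ref{distinctthm} builds on the Rankin--Selberg method of Lichtman and Pascadi \cite{LP}, which in turn draws on \cite{DK,LRS}. They remark that their theorem, applied to symmetric fourth powers, does not improve on \cite{Hum}. We enlarge the family by all twists that keep the conductor within the same bound, and we estimate the dual sums by higher moments, as Jutila \cite{Jut} did for Dirichlet polynomials.

\section{The Kuznetsov Formula}

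Until Section \ref{symsect}, implied constants may depend on $F$ and $\e$. Write $\A = \A_F$, $G = \SL_2$, $[G] = G(F) \backslash G(\A)$, $K = G(\widehat{\OO})$, $n(x) = \left(\begin{smallmatrix} 1 & x \\ 0 & 1 \end{smallmatrix}\right)$, and $a(y) = \diag(y,1)$. Let $\psi$ be the standard character of $F \backslash \A$ and $\fd$ the different. On $F_v$ we use Lebesgue measure or the Haar measure with $\vol(\OO_v) = 1$. On $G(F_v)$ we use the Haar measure $da \, dc \, dd/|c|_v$ in the coordinates $\left(\begin{smallmatrix} a & \ast \\ c & d \end{smallmatrix}\right)$. Then $G(\OO_{\fp})$ has volume $1 - \Nm\fp^{-2}$, so any product of these volumes is $\asymp 1$. We choose each $\pi \in \FF$ to have central character trivial on $\R_{>0}$, and take inner products of automorphic forms with respect to probability measures.

\begin{lemma}\label{orthlemma}
Let $\phi$ run through the union of orthonormal bases, consisting of smooth vectors, of all $\pi \in \FF$. For each $h \in \GL_2(\A)$, the functions $g \mapsto \phi(gh)$ are orthonormal on $[G]$.
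\end{lemma}

\begin{proof}
For $\phi_1 \in \pi_1$ and $\phi_2 \in \pi_2$, the inner product in question is a continuous function of $\det h$ in the compact group $F^{\times} \R_{>0} \backslash \A^{\times}$. Its Fourier coefficient at a character $\omega$ is $\langle \phi_1, \phi_2 \otimes \omega \rangle$. By the definition of $\FF$, this vanishes unless $\pi_1 = \pi_2$ and $\omega = 1$.
\end{proof}

Let $\rho$ be a representation of $G(\OO/\fq)$ of dimension $V$, and let $S$ consist of the archimedean places and the primes dividing $\fq$. If $m_{\rho}(\pi) \neq 0$ and $\fp \notin S$, then $\pi_{\fp}$ is a unitary twist of an unramified representation, and its $G(\OO_{\fp})$-fixed vectors form a line. The modulus $|\lambda_{\pi}(\fn)|$ of the Hecke eigenvalue is therefore defined for $\fn$ coprime to $\fq$, and
\begin{equation}\label{Heckelower}
|\lambda_{\pi}(\fp^{\ell})| = \sum_{j = 0}^{\ell} \Nm\fp^{(\ell - 2j) \theta_{\fp}(\pi)} \geq \Nm\fp^{\ell \theta_{\fp}(\pi)} \quad \text{if $\theta_{\fp}(\pi) > 0$.}
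\end{equation}

Fix such an $\fn$, and let $z$ be an id\`ele equal to $1$ at $S$ and generating $\fn\fd^{-1}$ outside $S$. Put $W_{\phi}(h) = \int_{F \backslash \A} \phi(n(x)h) \psi(-x) \, dx$. If $\phi \in \pi$ is smooth and fixed by $G(\OO_{\fp})$ for all $\fp \notin S$, the Rankin--Selberg formula for the Petersson norm \cite[Section 2.2]{MV} gives
\begin{equation}\label{RS}
\int_{F_S^{\times}} |W_{\phi}(a(yz))|^2 \, \frac{dy}{|y|_S} \asymp \frac{|\lambda_{\pi}(\fn)|^2}{\Nm\fn \, L^S(1,\ad \pi)} \|\phi\|^2,
\end{equation}
with constants depending only on $F$.

The geometric side has three ingredients. First, for $\Phi_{\infty} = \prod_{v \mid \infty} \Phi_v$ with $\Phi_v \in C_c^{\infty}(G(F_v))$, set
\[k_v(g) = \int_{G(F_v)} \Phi_v(gh) \overline{\Phi_v(h)} \, dh, \qquad \widehat{k}_v(y) = \int_{G(F_v)} k_v(g) \psi_v(y \tr g) \, dg,\]
and write $k = \prod k_v$ and $\widehat{k} = \prod \widehat{k}_v$. Second, for an additive character $\eta$ of $\OO_{\fq} = \prod_{\fp \mid \fq} \OO_{\fp}$, set
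\[S_{\rho}(\eta) = \E_{g \in G(\OO_{\fq})} \, \overline{\tr \rho(g)} \, \eta(\tr g),\]
where $\E$ denotes the mean value. Each $\xi \in F^{\times}$ gives such a character $\eta_{\xi}(x) = \prod_{\fp \mid \fq} \psi_{\fp}(\xi x)$. Third, call $\xi$ \emph{admissible} if $z/\xi$ is integral outside $S$. It then generates there an ideal $\fr = \fr(\xi)$ coprime to $\fq$, and we have the Kloosterman sum and Weil bound (see \cite{BM})
\begin{equation}\label{Weil}
\Kl(\xi) = \sum_{a \in (\OO/\fr)^{\times}} \prod_{\fp \mid \fr} \psi_{\fp}(\xi(a + \overline{a})) \ll \Nm\fr^{1/2 + \e} \, \Nm(\fn,\fr)^{1/2}.
\end{equation}

\begin{proposition}\label{Kuzprop}
With $\|\cdot\|_{\HS}$ the Hilbert--Schmidt norm,
\[\sum_{\pi \in \FF} \frac{m_{\rho}(\pi) \|\pi_{\infty}(\Phi_{\infty})\|_{\HS}^2 |\lambda_{\pi}(\fn)|^2}{L^S(1,\ad \pi)} \ll V k(I) + \Nm\fn \sum_{\xi \textup{ admissible}} \frac{|\Kl(\xi) S_{\rho}(\eta_{\xi}) \widehat{k}(\xi)|}{\Nm\fr^2}.\]
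\end{proposition}

\begin{proof}
Decompose $\rho = \bigoplus m_{\tau} \tau$ into irreducibles, and let $\Phi = \Phi_{\infty} \otimes \Phi_{\mathrm{fin}}$ with
\[\Phi_{\mathrm{fin}} = \vol(K)^{-1/2} \, 1_K \sum_{\tau} \sqrt{m_{\tau} \dim \tau} \; \overline{\tr \tau}.\]
By Schur orthogonality, $\KK(g) = \int_{G(\A)} \Phi(gh) \overline{\Phi(h)} \, dh$ equals $k \otimes 1_K \overline{\tr \rho}$, and
\[\|\pi(\Phi)\|_{\HS}^2 = \vol(K) \, m_{\rho}(\pi) \|\pi_{\infty}(\Phi_{\infty})\|_{\HS}^2.\]
Let $h = a(yz)$ with $y \in F_S^{\times}$. Then $W_{\pi(\Phi)\phi}(h)$ is the integral over $g \in [G]$ of $\phi(gh)$ against the Poincar\'e series
\[\int_{F \backslash \A} \sum_{\gamma \in G(F)} \Phi(h^{-1} n(-x) \gamma g h) \psi(-x) \, dx.\]
Lemma \ref{orthlemma}, Bessel's inequality, and unfolding give
\[\sum_{\pi} \sum_{\phi} |W_{\pi(\Phi)\phi}(h)|^2 \ll \int_{(F \backslash \A)^2} \sum_{\gamma \in G(F)} \KK(h^{-1} n(-x_1) \gamma n(x_2) h) \psi(x_2 - x_1) \, dx_1 \, dx_2.\]
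We multiply by $\Nm\fn$ and integrate against $dy/|y|_S$. By \eqref{RS}, the left side becomes the sum in the proposition, up to constants.

An upper triangular $\gamma$ contributes only if its diagonal is $\pm I$. These terms give a constant multiple of
\[\sum_{\pm} \int_{\A} \KK(\pm n(x/yz)) \psi(x) \, dx = |z| \, |y|_S \sum_{\pm} \int_{F_S} \KK_S(\pm n(x)) \psi_S(xy) \, dx.\]
As $|z| \asymp 1/\Nm\fn$, Fourier inversion shows that their total contribution is $\ll \sum_{\pm} |\KK_S(\pm I)| \leq 2Vk(I)$.

Every other $\gamma$ is uniquely of the form $n(\beta_1) \left(\begin{smallmatrix} 0 & -\xi \\ 1/\xi & 0 \end{smallmatrix}\right) n(\beta_2)$. After unfolding and substituting $a = -x_1/\xi$ and $d = x_2/\xi$, the terms with a given $\xi \in F^{\times}$ become
\[\int_{\A^2} \KK\begin{pmatrix} a & \ast \\ yz/\xi & d \end{pmatrix} \psi(\xi(a + d)) \, da \, dd.\]
The factor outside $S$ is $\Kl(\xi)/\Nm\fr^2$ if $\xi$ is admissible, and zero otherwise. By our choice of Haar measure, the factor at $S$ integrates over $y$ to
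\[\int_{G(F_S)} \KK_S(g) \psi_S(\xi \tr g) \, dg = \vol(G(\OO_{\fq})) \, S_{\rho}(\eta_{\xi}) \widehat{k}(\xi).\]

It remains to justify exchanging the sum over $\xi$ with the integral over $y$; here constants may depend on all the data. Right translation by $n(x)$ replaces $d$ by $d + cx$, where $c = y/\xi$ is the lower left entry at $S$. Since $\KK_S$ is smooth, the factor at $S$ is therefore bounded by a multiple of $\prod_{v \in S} (1 + |\xi c|_v)^{-2} \iint 1_{\Omega} \, da \, dd$ for a fixed compact set $\Omega \subset G(F_S)$. The map $g \mapsto c$ is a submersion, so the integral of this bound over $y$ is $\ll \prod_{v \in S} \min\{1, |\xi|_v^{-1}\}$. The $\xi$ with a given $\fr$ lie in one coset of the $S$-units and satisfy $|\xi|_S \asymp 1/\Nm\fr$, so the sum of this product over them is $\ll (\log 2\Nm\fr)^{|S|}$. The sum over $\fr$ then converges by \eqref{Weil}.
\end{proof}

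\section{Conductors and Multiplicities}

Let $\sigma$ be a generic irreducible representation of $\GL_2(F_{\fp})$ with central character $\omega_{\sigma}$, and let $c(\cdot)$ denote the conductor exponent. Let $H(\alpha)$ and $H_1(\alpha)$ be the subgroups of $G(\OO_{\fp})$ of matrices congruent modulo $\fp^{\alpha}$ to $I$ and to $\left(\begin{smallmatrix} 1 & \ast \\ 0 & 1 \end{smallmatrix}\right)$ respectively. Let $\ell(\sigma)$ be the least $\alpha \geq 0$ with $\sigma^{H(\alpha)} \neq 0$; it is unchanged by twisting.

\begin{lemma}\label{locallemma}
Let $\alpha \geq 1$.
\begin{enumerate}
\item We have $\ell(\sigma) \leq \alpha$ if and only if the Langlands parameter of some twist of $\sigma$ has all its ramification breaks at most $\alpha - 1$. In this case, $\dim \sigma^{H(\alpha)} \geq \varphi(\fp^{\alpha})$.
\item We have $\dim \sigma^{H_1(\alpha)} \leq 2(\alpha + 1) \Nm\fp^{\alpha - \ell(\sigma)}$.
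\end{enumerate}
\end{lemma}

\begin{proof}
Let $J(\alpha)$ and $K_1(\alpha)$ be the subgroups of $\GL_2(\OO_{\fp})$ of matrices congruent modulo $\fp^{\alpha}$ to $\left(\begin{smallmatrix} \ast & 0 \\ 0 & 1 \end{smallmatrix}\right)$ and to $\left(\begin{smallmatrix} \ast & \ast \\ 0 & 1 \end{smallmatrix}\right)$. The determinant maps them onto $\OO_{\fp}^{\times}$ with kernels $H(\alpha)$ and $H_1(\alpha)$. Hence
\[\sigma^{H(\alpha)} = \bigoplus_{\omega} (\sigma \otimes \omega)^{J(\alpha)}, \qquad \sigma^{H_1(\alpha)} = \bigoplus_{\omega} (\sigma \otimes \omega)^{K_1(\alpha)},\]
where $\omega$ runs over the characters of $\OO_{\fp}^{\times}$, each extended to $F_{\fp}^{\times}$. By \cite{Cas}, $\dim \sigma^{K_1(\alpha)} = \max\{0, \alpha + 1 - c(\sigma)\}$.

The group $J(\alpha)$ is conjugate to $(1 + \fp^{\alpha}) K_1(2\alpha)$. Thus $\sigma^{J(\alpha)} \neq 0$ exactly when $c(\sigma) \leq 2\alpha$ and $c(\omega_{\sigma}) \leq \alpha$. For a principal series or special representation, this says that the inducing characters have conductor exponent at most $\alpha$. A supercuspidal parameter has the single break $c(\sigma)/2 - 1$. So in every case the condition says that all breaks are at most $\alpha - 1$. It is preserved under twisting by the $\varphi(\fp^{\alpha})$ characters with $c(\omega) \leq \alpha$, which proves (1).

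For (2), we show that at most $2\Nm\fp^{\alpha - \ell(\sigma)}$ characters $\omega$ satisfy $c(\sigma \otimes \omega) \leq \alpha$. If $\sigma = \omega_1 \boxplus \omega_2$, the larger of $c(\omega_1 \omega)$ and $c(\omega_2 \omega)$ is at least $\ell(\sigma)$. The smaller is then at most $\alpha - \ell(\sigma)$, and the claim follows. If $\sigma$ is special or supercuspidal, we may twist so that $c(\sigma) \leq \alpha$, and then $\ell(\sigma) \leq \lceil \alpha/2 \rceil$ by (1). When $c(\omega) > \alpha/2$ we have $c(\sigma \otimes \omega) = 2c(\omega) > \alpha$. This leaves at most $\Nm\fp^{\lfloor \alpha/2 \rfloor} \leq \Nm\fp^{\alpha - \ell(\sigma)}$ characters.
\end{proof}

For $\pi \in \FF$, put $\fl(\pi) = \prod_{\fp} \fp^{\ell(\pi_{\fp})}$. If $m_{\rho}(\pi) \neq 0$, then $\fl(\pi) \mid \fq$, so the conductor of $\ad \pi$ divides $\fq^3$ by Lemma \ref{locallemma}(1). The value $L(1,\ad \pi)$ is bounded by any positive power of the analytic conductor (see \cite{Li} and \cite[Section 2.2]{MV}). Hence
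\begin{equation}\label{adbound}
L^S(1,\ad \pi) \ll (T \Nm\fq)^{\e} \quad \text{for $\pi \in \FF(T)$ with $m_{\rho}(\pi) \neq 0$.}
\end{equation}

\section{Bounds for Sums of Kloosterman Sums}

For $\fc \mid \fq^{\infty}$, let $M_{\rho}(\fc)$ be the sum of $|S_{\rho}(\eta)|^2$ over the characters $\eta$ of conductor exactly $\fc$. The following is the Weil bound in mean square.

\begin{lemma}\label{Plancherellemma}
For every $\rho$, we have $M_{\rho}(\fc) \ll V^2 \Nm\fc^{-2 + \e}$.
\end{lemma}

\begin{proof}
By Minkowski's inequality, we may assume that $\rho$ is irreducible. If it does not factor through $G_{\fc} = G(\OO/\fc)$, then averaging over the kernel of reduction shows that $S_{\rho}(\eta) = 0$. Otherwise, fix one $\eta$ of conductor $\fc$; the others are $\eta_u(x) = \eta(ux)$ with $u \in (\OO/\fc)^{\times}$. For a $2 \times 2$ matrix $B$ over $\OO/\fc$, put
\[\Psi(B) = \sum_{g \in G_{\fc}} \overline{\tr \rho(g)} \, \eta(\tr gB).\]
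The Plancherel formula on the additive group of matrices gives
\[\sum_{B} |\Psi(B)|^2 = \Nm\fc^4 \sum_{g \in G_{\fc}} |\tr \rho(g)|^2 = \Nm\fc^4 |G_{\fc}|.\]
As $\eta_u(\tr g)$ is a class function, Schur's lemma gives
\[\Psi(u h^{-1}) = |G_{\fc}| \, S_{\rho}(\eta_u) \, \overline{\tr \rho(h)}/V \quad \text{for $h \in G_{\fc}$.}\]
A matrix $B$ has $O(\Nm\fc^{\e})$ representations as $uh^{-1}$, because $u^2 = \det B$. Summing over $u$ and $h$, we get $|G_{\fc}|^3 V^{-2} M_{\rho}(\fc) \ll \Nm\fc^{4 + \e} |G_{\fc}|$. Finally, $|G_{\fc}| \asymp \Nm\fc^3$.
\end{proof}

\begin{lemma}\label{Dlemma}
The bound
\begin{equation}\label{Ddef}
M_{\rho}(\fc) \ll D^2 \Nm\fc^{\e} \quad \text{for all $\fc \mid \fq^{\infty}$}
\end{equation}
holds with $D = V^{1/3}$ in case \textup{(1)} of Theorem \ref{fieldthm}, and with $D = 1$ in case \textup{(2)}.
\end{lemma}

\begin{proof}
If $\rho$ is induced from a character $\chi$ of an open subgroup $H \subset G(\OO_{\fq})$, then $S_{\rho}(\eta) = \E_{g \in H} \overline{\chi}(g) \eta(\tr g)$. Thus $M_{\rho}(\fc) \leq \Nm\fc$. Case (1) follows from this and Lemma \ref{Plancherellemma}, since $\min\{x, V^2/x^2\} \leq V^{2/3}$.

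Now let $H$ consist of the matrices that are upper triangular modulo $\fq$. Their entries $a \in \OO_{\fq}^{\times}$, $b \in \OO_{\fq}$, and $c \in \fq\OO_{\fq}$ are independent and uniformly distributed, and $\tr g = a + u/a$ with $u = 1 + bc$ a unit. We apply the Cauchy--Schwarz inequality in $b,c$ and sum over all characters of $\OO/\fc$. This bounds $M_{\rho}(\fc)$ by
\[\frac{\Nm\fc}{\varphi(\fc)^2} \max_{u} \#\left\{a,a' \in (\OO/\fc)^{\times} : (a - a')(aa' - u) = 0\right\}.\]
A solution modulo $\fp^j$ satisfies $a' \equiv a \pmod{\fp^l}$ and $a' \equiv u/a \pmod{\fp^{j - l}}$ for some $0 \leq l \leq j$. With $m = \min\{l, j - l\}$, this forces $a^2 \equiv u \pmod{\fp^m}$. There are $O(\Nm\fp^{j - m})$ such $a$, and at most $\Nm\fp^m$ choices of $a'$ for each. So there are $O((j + 1)\Nm\fp^j)$ solutions, and \eqref{Ddef} holds with $D = 1$.

If $\rho$ is irreducible, then $\E |\tr \rho|^2 = 1$. Parseval's identity and the Cauchy--Schwarz inequality give
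\[M_{\rho}(\fc) \leq \Nm\fc \sum_{t \in \OO/\fc} \left|\E_g \tr \rho(g) 1_{\tr g \equiv t}\right|^2 \leq \Nm\fc \max_t \E_g 1_{\tr g \equiv t}.\]
For each $a$, the congruence $bc \equiv a(t - a) - 1 \pmod{\fc}$ has $O(\Nm\fc^{1 + \e})$ solutions. Hence the last mean value is $O(\Nm\fc^{-1 + \e})$.
\end{proof}

\begin{lemma}\label{sumlemma}
Assume \eqref{Ddef}, and suppose that $\widehat{k}_v(y) \ll \min\{Q_v, P_v/|y|_v\}$ with $P_v, Q_v \geq 1$ for each $v \mid \infty$. Put $P = \prod P_v$ and $Q = \prod Q_v$. Then
\[\Nm\fn \sum_{\xi \textup{ admissible}} \frac{|\Kl(\xi) S_{\rho}(\eta_{\xi}) \widehat{k}(\xi)|}{\Nm\fr^2} \ll (Q \Nm(\fn\fq))^{\e} \left(VP + D \sqrt{PQ\Nm\fn}\right).\]
\end{lemma}

\begin{proof}
Write $\xi\fd = \fn\fb(\fc\fr)^{-1}$ with $\fb,\fc \mid \fq^{\infty}$ coprime, so that $\eta_{\xi}$ has conductor $\fc$. We divide the sum into blocks by fixing $\fb$, $\fc$, and powers of two $Y_v$ with $Y_v \leq |\xi|_v < 2Y_v$ for $v \mid \infty$. Put $Y = \prod Y_v$ and $R = \Nm(\fn\fb)/(Y\Nm\fc)$. In a nonempty block we have $\Nm\fr \asymp R$, so $R \gg 1$. Each $\fr$ occurs $O(1)$ times in the block, so \eqref{Weil} gives
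\[\sum_{\xi} |\Kl(\xi)|^2 \ll R^{2 + \e} \Nm\fn^{\e}.\]

The numbers $1/\xi$ lie in the fractional ideal $\fa = \fc\fd(\fn\fb)^{-1}$, and in an archimedean box of volume $\asymp R\Nm\fa$. If $\eta_{\xi} = \eta_{\xi'}$, then $1/\xi - 1/\xi' \in \fa\fc$. A box whose volume is a small multiple of $\Nm(\fa\fc)$ contains at most one point of each coset of $\fa\fc$, as one sees by taking the norm of a difference. Each character therefore occurs $O(1 + R/\Nm\fc)$ times. We apply Lemma \ref{Plancherellemma} to the first of these two terms and \eqref{Ddef} to the second:
\[\sum_{\xi} |S_{\rho}(\eta_{\xi})|^2 \ll \Nm\fc^{\e} \left(\frac{V^2}{\Nm\fc^2} + \frac{D^2 R}{\Nm\fc}\right).\]
By the Cauchy--Schwarz inequality, the block contributes
\[\ll (R\Nm(\fn\fc))^{\e} \left(\frac{VY}{\Nm\fb} + D \sqrt{\frac{Y\Nm\fn}{\Nm\fb}}\right) \prod_{v \mid \infty} \min\left\{Q_v, \frac{P_v}{Y_v}\right\}.\]
With $U_v = Y_v Q_v/P_v$ and $Z = \Nm\fb \prod_v \max\{1, 1/U_v\}$, this is
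\[\ll (R\Nm(\fn\fc))^{\e} \left(VP + D\sqrt{PQ\Nm\fn}\right) Z^{-1/2}.\]
We have $R \, \Nm\fc \prod_v U_v = \Nm(\fn\fb) Q/P$ and $R \gg 1$. Hence $R\Nm\fc$, $\Nm\fb$, $\Nm\fc$, and every $U_v^{\pm 1}$ are $O(ZQ\Nm\fn)$. In particular, there are $O((2^j Q\Nm(\fn\fq))^{\e})$ nonempty blocks with $2^j \leq Z < 2^{j + 1}$. Summing over $j \geq 0$ completes the proof.
\end{proof}

\section{Bounds for Test Functions}

Let $v$ be archimedean. Write $\|g\|$ for the Euclidean norm of a matrix, $\|g\|_v = \|g\|^{\nu_v}$, and $\delta(g) = \min_{\pm} \|g \pm I\|$. Let $\{X_j\}$ be a real basis of the left-invariant vector fields on $G(F_v)$, and let $|\nabla^l k_v|$ be the sum of the absolute values of the derivatives of order $l$.

\begin{lemma}\label{partslemma}
We have
\[|y|_v |\widehat{k}_v(y)| \ll \sum_{l = 0}^{\nu_v} \int_{G(F_v)} |\nabla^l k_v(g)| \, \|g\|^{\nu_v - l} \delta(g)^{l - 2\nu_v} \, dg.\]
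\end{lemma}

\begin{proof}
Write $\psi_v(y \tr g) = e^{i|y|u(g)}$, where $|y|$ is the usual modulus and $u$ is a real linear function of $\tr g$. All derivatives of $u$ are $O(\|g\|)$. As $X_j \tr g = \tr(gX_j)$, we have
\[\sum_j (X_j u)^2 \asymp \left\|g - \tfrac{1}{2}(\tr g) I\right\|^2 \asymp \delta(g)^2.\]
The vector field $\sum_j (X_j u) X_j/\sum_j (X_j u)^2$ multiplies $e^{i|y|u}$ by $i|y|$. The derivatives of order $l$ of its coefficients are $O(\|g\|^l \delta(g)^{-l - 1})$. We integrate by parts $\nu_v$ times outside small balls about $\pm I$. The boundary terms tend to zero with the radii, because $G(F_v)$ has dimension $3\nu_v > 2\nu_v$.
\end{proof}

\begin{lemma}\label{testlemma}
\leavevmode
\begin{enumerate}
\item For $T \geq 1$, there is a $\Phi_v$ such that $\|\pi_v(\Phi_v)\|_{\HS}^2 \gg T^{\nu_v}$ for all $\pi \in \FF(T)$, and
\[k_v(I) \ll T^{3\nu_v}, \qquad \widehat{k}_v(y) \ll \min\{1, T^{2\nu_v}/|y|_v\}.\]
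\item For $X \geq 1$, there is a $\Phi_v$ such that $\|\pi_v(\Phi_v)\|_{\HS}^2 \gg X^{2\theta_v(\pi)}$ whenever $\theta_v(\pi) > 0$, and
\[k_v(I) \ll 1, \qquad \widehat{k}_v(y) \ll \min\{X, (\log 2X)^2/|y|_v\}.\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $\Phi_v \geq 0$ of integral $1$, supported within distance $c_0/T$ of $I$, with derivatives of order $l$ of size $O(T^{3\nu_v + l})$. Here $c_0$ is a small constant. Then $k_v \geq 0$ has integral $1$, is supported within $O(1/T)$ of $I$, and satisfies the same derivative bounds. The estimates for $k_v(I)$ and $\widehat{k}_v$ follow from this and Lemma \ref{partslemma}.

The sum $U$ of the $\mathrm{SO}(2)$- or $\mathrm{SU}(2)$-types in $\pi_v$ of weight at most $3T$ in absolute value has dimension $\gg T^{\nu_v}$. For a suitable basis, $\sum_j X_j^2$ is a linear combination of the Casimir operators of $G(F_v)$ and of its maximal compact subgroup. Therefore $\|X_j u\| \ll T\|u\|$ for $u \in U$. If $c_0$ is small enough, $\|\pi_v(\Phi_v)u - u\| \leq \|u\|/2$ on $U$, so $\|\pi_v(\Phi_v)\|_{\HS}^2 \geq \frac{1}{4} \dim U$.

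For (2), take $\Phi_v(g) = X^{-1/2} w(\|g\|_v^2/X)$, where $w \geq 0$ is smooth, equals $1$ on $[0,8]$, and vanishes on $[9,\infty)$. The ball $B_Y = \{\|g\|_v^2 \leq Y\}$ has volume $\asymp Y$ for $Y \geq 8$. Hence $k_v(I) = \|\Phi_v\|_2^2 \ll 1$ and $|\widehat{k}_v(y)| \leq \|\Phi_v\|_1^2 \ll X$. Every left or right derivative of $\Phi_v$ is $O(X^{-1/2} 1_{B_{9X}})$. Matrix coefficients of spherical unit vectors in the regular representation are bounded by the Harish-Chandra function $\Xi$ \cite{CHH}. So for $l \leq 2$,
\[|\nabla^l k_v(g)| \ll X^{-1} \vol(B_{9X} \cap g^{-1} B_{9X}) \ll \Xi(g) \ll \|g\|_v^{-1} \log(2\|g\|_v).\]
As $k_v$ is supported in $\|g\|_v \leq 9X$, Lemma \ref{partslemma} gives $|y|_v |\widehat{k}_v(y)| \ll (\log 2X)^2$.

If $\theta = \theta_v(\pi) > 0$, then the restriction of $\pi_v$ to $G(F_v)$ is spherical. Its spherical function is the mean of $\|eg\|_v^{2\theta - 1}$ over unit row vectors $e$, so it is at least $\|g\|_v^{2\theta - 1}$. Thus $\pi_v(\Phi_v)$ acts on the spherical vector by a scalar $\gg X^{-1/2} \cdot X \cdot X^{\theta - 1/2} = X^{\theta}$.
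\end{proof}

\section{Density Theorems for Hecke and Laplacian Eigenvalues}

\begin{proof}[Proof of Theorem \ref{fieldthm}, cases \textup{(1)} and \textup{(2)}]
By Lemma \ref{Dlemma}, \eqref{Ddef} holds with $D = V^{1 - A/4}$. Put $X = V^{A/2} T^{4(\nu - \nu_v)}$, so that $D\sqrt{X} = VT^{2(\nu - \nu_v)}$. Note that $V \leq \Nm\fq^3$.

Suppose first that $v = \fp$ is finite. We use Lemma \ref{testlemma}(1) at every archimedean place, so that $P = T^{2\nu}$ and $Q = 1$. Proposition \ref{Kuzprop}, Lemma \ref{sumlemma}, and \eqref{adbound} give, after division by $T^{\nu}$,
\[\sum_{\pi \in \FF(T)} m_{\rho}(\pi) |\lambda_{\pi}(\fn)|^2 \ll (T\Nm(\fn\fq))^{\e} \left(VT^{2\nu} + D\sqrt{\Nm\fn}\right).\]
Take $\fn = \fp^{\ell}$ with $X/\Nm\fp < \Nm\fn \leq X$. By \eqref{Heckelower}, every $\pi$ with $\theta_{\fp}(\pi) \geq \theta$ has $|\lambda_{\pi}(\fn)|^2 \geq (X/\Nm\fp)^{2\theta}$, and the result follows.

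If $v$ is archimedean, we take $\fn = \OO$, and use Lemma \ref{testlemma}(2) at $v$ and Lemma \ref{testlemma}(1) at the other archimedean places. Now $P \asymp T^{2(\nu - \nu_v)} (\log 2X)^2$ and $Q = X$, and we obtain
\[X^{2\theta} \sum_{\substack{\pi \in \FF(T) \\ \theta_v(\pi) \geq \theta}} m_{\rho}(\pi) \ll (TX\Nm\fq)^{\e} \left(VT^{2(\nu - \nu_v)} + D\sqrt{X}\right). \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{fieldthm}, case \textup{(3)}]
Let $\fl \mid \fq$, and apply case (1) to the regular representation of $G(\OO/\fl)$, which has dimension $\asymp \Nm\fl^3$. By Lemma \ref{locallemma}(1), each $\pi$ with $\fl(\pi) \mid \fl$ is counted at least $\varphi(\fl)$ times. Therefore
\begin{multline}\label{classes}
\#\{\pi \in \FF(T) : \fl(\pi) \mid \fl, \ \theta_v(\pi) \geq \theta\} \\
\ll (\Nm v)^{2\theta} (T\Nm\fl)^{\e} \left(\Nm\fl^2 \, T^{2(\nu - \nu_v)}\right)^{1 - 4\theta}.
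\end{multline}
For $\rho$ as in case (3), we have $V \asymp \Nm\fq^2$. Frobenius reciprocity and Lemma \ref{locallemma}(2) give $m_{\rho}(\pi) \ll \Nm\fq^{1 + \e}/\Nm\fl(\pi)$. Sorting by $\fl = \fl(\pi)$, we find that the sum in the theorem is
\[\ll (\Nm v)^{2\theta} (T\Nm\fq)^{\e} \left(T^{2(\nu - \nu_v)}\right)^{1 - 4\theta} \Nm\fq \sum_{\fl \mid \fq} \Nm\fl^{1 - 8\theta}.\]
By \eqref{KimSarnak} we may assume that $\theta < 1/8$, and then the last sum is $O(\Nm\fq^{1 - 8\theta + \e})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Heckethm} and \ref{Laplacethm}]
By strong approximation, Maa\ss{} cusp forms for $(\Gamma,\chi)$ are cusp forms on $[G]$ of weight $\kappa$ on which the closure of $\Gamma$ in $K$ acts by $\overline{\chi}$. The cuspidal spectrum of $G$ is spanned by restrictions of cusp forms on $\GL_2$ \cite{LL}. The dihedral part is tempered, and by Lemma \ref{orthlemma} the rest is $\bigoplus_{\pi \in \FF} \pi$. Each weight occurs at most once in $\pi_{\infty}$. So $\pi$ contributes a space of dimension at most $m_{\rho}(\pi)$, where $\rho$ is induced from $\overline{\chi}$ and has dimension $V$. We now apply Theorem \ref{fieldthm} with $F = \Q$.

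To absorb the factor $q^{\e}$, we check that $q \ll V^4$. A congruence subgroup of index $V$ contains $\Gamma(m)$ for some $m \ll V$ \cite[Section 6.1]{LS}. On the closure of $\Gamma(m)$, the character $\chi$ is trivial on commutators of diagonal with unipotent matrices. It is hence trivial on upper and lower unipotent matrices with off-diagonal entry in $24m^2\widehat{\Z}$. By the Iwahori decomposition, the closed group that these generate contains the principal congruence subgroup of level $(24m^2)^2$.
\end{proof}

\section{Improving the Exponent via Symmetric Powers}\label{symsect}

We now prove Theorem \ref{distinctthm}. Let $F = \Q$, and let $v$ be $p$ or $\infty$; in the latter case take $T = 1$. Implied constants may depend on $v$ and $\e$. Put $C = (qT)^{25}$.

To each $\pi \in \FF(T)$ generated by a Maa\ss{} form, with $\fl(\pi) \mid q$ and $\theta_v(\pi) \geq \theta$, attach $\Pi = \sym^4 \pi \otimes \omega_{\pi}^{-2}$. This is automorphic on $\GL_5$, with the expected parameter at every place \cite{Kim,Hen}. It is cuspidal by \cite[Theorem 3.3.7]{KS}, since dihedral, tetrahedral, and octahedral representations are tempered everywhere. It has trivial central character, it is unchanged when $\pi$ is twisted, and it determines the Laplacian eigenvalue and $\theta_v(\pi)$. So it suffices to bound the number $M$ of distinct $\Pi$.

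Choose $\gg q^{1 - \e}$ even Dirichlet characters $\chi$ modulo $q$ with distinct fifth powers, and form the twists
\begin{equation}\label{family}
\Pi \otimes \chi |\cdot|^{i\tau}, \qquad \tau \in \Z, \quad 0 \leq \tau < T.
\end{equation}
Comparing central characters, we see that these are distinct, and that two of them differ by a power of $|\cdot|$ only if they have the same $\Pi$ and $\chi$. There are $\gg M(qT)^{1 - \e}$ of them. Let $\Pi_1, \ldots, \Pi_R$ be any $R$ of them, and write
\[L_{jl}(s) = \sum_{(n,q) = 1} \frac{\lambda_{jl}(n)}{n^s}\]
for the Rankin--Selberg $L$-function of $\Pi_j \times \widetilde{\Pi}_l$ without its factors at $q\infty$. It is entire unless $\Pi_j = \Pi_l \otimes |\cdot|^{i\tau}$, in which case its only pole is a simple one at $1 - i\tau$. By \cite[Theorem 2]{Li}, the residue and $L_{jj}(1 + \e)$ are $O(C^{\e})$.

We use Cauchy's identity as in \cite{BTZ,LP}. For $n = \prod \ell^{e_{\ell}}$ coprime to $q$, let $x_j(n)$ be the vector with entries $\prod_{\ell} s_{\mu_{\ell}}(A_j(\ell))$. Here $\mu_{\ell}$ runs over the partitions of $e_{\ell}$, $s_{\mu}$ is the Schur polynomial, and $A_j(\ell)$ is the Satake parameter of $\Pi_j$ at the prime $\ell$. Then
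\begin{equation}\label{Cauchy}
\lambda_{jl}(n) = \langle x_j(n), x_l(n) \rangle,
\end{equation}
and one entry of $x_j(n)$ is the Hecke eigenvalue $\lambda_{\Pi_j}(n)$. In particular, $2|\lambda_{jl}(n)| \leq \lambda_{jj}(n) + \lambda_{ll}(n)$.

\begin{lemma}\label{gammalemma}
We have $L_{jl}(s) = \gamma_{jl}(s) L_{lj}(1 - s)$, where $\gamma_{jl}(s)$ is holomorphic for $|\Re s| \leq 1/9$ and satisfies $\gamma_{jl}(s) \ll C^{1/2 - \Re s + \e} (1 + |s|)^{25}$ there.
\end{lemma}

\begin{proof}
The function $\gamma_{jl}$ is the product of the local gamma factors at $q\infty$. Write $\sigma = \Re s$. By \eqref{KimSarnak}, each local parameter of $\Pi_j \times \widetilde{\Pi}_l$ is a sum of tempered summands and of pairs $\varrho |\cdot|^{\pm \beta}$ with $\varrho$ tempered and $0 < \beta \leq 7/8$. The local $L$-factors at $1 - s$ are thus holomorphic for $\sigma < 1/8$. At infinity, Stirling's formula gives the bound $O((T + |s|)^{25(1/2 - \sigma)})$.

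Let $\ell^{\alpha} \parallel q$. By Lemma \ref{locallemma}(1), the parameter at $\ell$ has all breaks at most $\alpha - 1$. Its conductor exponent $c$ and the degree $b$ of its $L$-factor therefore satisfy $c + b \leq 25\alpha$. The epsilon factor has modulus $\ell^{c(1/2 - \sigma)}$, and the $L$-factor at $1 - s$ is $O(1)$. In the reciprocal of the $L$-factor at $s$, a linear factor from a tempered summand is at most $1 + \ell^{-\sigma} \ll \ell^{1/2 - \sigma}$. Two linear factors from a pair have product at most $(1 + \ell^{7/8 - \sigma})(1 + \ell^{-\beta - \sigma})$, and more precisely at most $(1 + \ell^{\beta - \sigma})(1 + \ell^{-\beta - \sigma}) \ll \ell^{1 - 2\sigma}$. So the gamma factor is $O(\ell^{25\alpha(1/2 - \sigma)})$.
\end{proof}

Suppose that $\beta = -1$, or that $\beta \in [5/6,7/8]$ and $L_{jl}(\beta) = 0$. For $Y \geq 1$, Mellin inversion and a contour shift give
\begin{equation}\label{Mellin}
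\sum_{n} \lambda_{jl}(n) \left(\frac{Y}{n}\right)^{\beta} e^{-n/Y} = \Delta_{jl} + \frac{1}{2\pi i} \int_{(-\e)} \Gamma(s - \beta) Y^s \gamma_{jl}(s) L_{lj}(1 - s) \, ds.
\end{equation}
Here $\Delta_{jl}$ comes from the pole of $L_{jl}$. The decay of the gamma function shows that $\sum_l |\Delta_{jl}| \ll C^{\e} Y$, even if $\beta$ depends on $j$ and $l$.

\begin{lemma}\label{momentlemma}
Let $D_{jl} = \sum_{H \leq m < 2H} b_m \lambda_{jl}(m)$ with $H \geq 1$ and $|b_m| \leq 1$. Then $\sum_{j,l} |D_{jl}| \ll (CH)^{\e} H R^2$. If $r \in \{2,3\}$ and $H^r \geq RC^{1/2}$, then
\[\sum_{j,l} |D_{jl}| \ll (CH)^{\e} H R^{2 - 1/(2r)}.\]
\end{lemma}

\begin{proof}
The first bound follows from $L_{jj}(1 + \e) \ll C^{\e}$. The integral in \eqref{Mellin} is $O(C^{1/2 + \e})$. Taking $\beta = -1$ and using \eqref{Cauchy}, we obtain for all complex numbers $c_j$ that
\[\sum_{Y \leq n \leq 8Y} \Big\|\sum_j c_j x_j(n)\Big\|^2 \ll C^{\e} (Y + RC^{1/2}) \sum_j |c_j|^2.\]
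By duality, for any vectors $w(n)$,
\begin{equation}\label{sieve}
\sum_j \Big|\sum_{Y \leq n \leq 8Y} \langle x_j(n), w(n) \rangle\Big|^2 \ll C^{\e} (Y + RC^{1/2}) \sum_n \|w(n)\|^2.
\end{equation}

Fix $l$, and let $\Lambda(n)$ be the Dirichlet coefficients of $L_{ll}(s)^{r^2}$. We claim that for $n = m_1 \cdots m_r$, the product $\lambda_{jl}(m_1) \cdots \lambda_{jl}(m_r)$ equals $\langle x_j(n), w \rangle$ for some $w$ independent of $j$ with $\|w\|^2 \leq \Lambda(n)$. By multiplicativity, we may take $n = \ell^e$. By Cauchy's identity, the product is a Fourier coefficient of
\[\sum_{|\mu| = e} s_{\mu}(A_j(\ell)) \overline{s_{\mu}(z_1 A_l(\ell), \ldots, z_r A_l(\ell))}\]
on the torus $|z_1| = \cdots = |z_r| = 1$. By the same identity, the sum of the squared moduli of the second factors is the coefficient of $x^e$ in
\[\prod_{1 \leq a,b \leq r} \sum_{m \geq 0} \lambda_{ll}(\ell^m) (z_a \overline{z_b} x)^m.\]
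This is at most $\Lambda(\ell^e)$, which proves the claim.

It follows that $D_{jl}^r = \sum_n \langle x_j(n), w(n) \rangle$, where $H^r \leq n \leq 8H^r$ and $\sum_n \|w(n)\|^2 \ll (CH)^{\e} H^r$. By \eqref{sieve}, $\sum_j |D_{jl}|^{2r} \ll (CH)^{\e} H^{2r}$. We conclude by applying H\"older's inequality and summing over $l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distinctthm}]
Put $Y = C^{2/(1 + 24\theta)}$ and $R_0 = Y^{1 - 8\theta}$. Then
\[Y = C^{1/2} R_0^{3/4}, \qquad Y^{8\theta} = C^{1/2} R_0^{-1/4}, \qquad R_0 = (qT)^{E(\theta) + 1} \leq C^{2/21},\]
the last inequality because $\theta \geq 5/48$. We show that if $R_0 \leq R \leq C^{1/10}$, then $R \ll C^{\e} R_0$. Since $2/21 < 1/10$ and we may assume that $C$ is large, this bounds the whole family \eqref{family}, and gives $M \ll (qT)^{E(\theta) + \e}$.

If $v = p$, put $\beta_j = -1/2$. If $v = \infty$, put $\beta_j = 4\theta_{\infty}(\pi_j)$, where $\pi_j$ gives rise to $\Pi_j$. In the latter case $L_{jl}(\beta_j + \beta_l) = 0$, because the archimedean factor has a pole there while the completed $L$-function does not. Let $G_{jl}$ be the left side of \eqref{Mellin} with $\beta = \beta_j + \beta_l$. For $|c_j| = 1$, \eqref{Cauchy} gives
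\[\sum_{j,l} |G_{jl}| \geq \sum_n e^{-n/Y} \Big\|\sum_j c_j \left(\frac{Y}{n}\right)^{\beta_j} x_j(n)\Big\|^2.\]
If $v = \infty$, we keep the term $n = 1$ and take $c_j = 1$. If $v = p$, we keep the power $n$ of $p$ with $Y/p < n \leq Y$. The Satake parameters of $\Pi_j$ at $p$ have a common argument, so $|\lambda_{\Pi_j}(n)| \geq n^{4\theta}$, and we choose $c_j$ to make $c_j \lambda_{\Pi_j}(n)$ positive. In both cases,
\begin{equation}\label{lower}
\sum_{j,l} |G_{jl}| \gg R^2 Y^{8\theta}.
\end{equation}

For an upper bound, split the Dirichlet series $L_{lj}(1 - s)$ in \eqref{Mellin} into dyadic ranges $H \leq m < 2H$. For each range we may move the contour to any line $\Re s = \sigma \in [-\e,1/9]$. By Lemma \ref{gammalemma}, the integrand is then
\[\ll e^{-|\Im s|} C^{1/2 + \e} \left(\frac{YH}{C}\right)^{\sigma} \frac{|D_{lj}|}{H},\]
where $D_{lj}$ is as in Lemma \ref{momentlemma} with $b_m = (m/H)^{s - 1}$. We sum over $j$ and $l$, using $Y \leq C^{1/2} R^{3/4}$ and $C \geq R^{10}$.
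\begin{itemize}
\item If $H^2 \geq RC^{1/2}$, we take $\sigma = -\e$ and $r = 2$, which saves $R^{1/4}$. The sum over $H$ converges on applying Lemma \ref{momentlemma} with $\e/2$.
\item If $H^2 < RC^{1/2} \leq H^3$, then $YH/C \leq R^{5/4} C^{-1/4} \leq R^{-5/4}$. We take $\sigma = 1/9$ and $r = 3$, which saves $R^{5/36 + 1/6} \geq R^{1/4}$.
\item If $H^3 < RC^{1/2}$, then $YH/C \leq R^{13/12} C^{-1/3} \leq R^{-9/4}$. We take $\sigma = 1/9$ and the first bound of Lemma \ref{momentlemma}, which saves $R^{1/4}$.
\end{itemize}
Hence $\sum_{j,l} |G_{jl}| \ll C^{\e} (RY + R^{7/4} C^{1/2})$. Comparison with \eqref{lower} gives
\[1 \ll C^{\e} \left(\frac{R_0}{R} + \left(\frac{R_0}{R}\right)^{1/4}\right),\]
and so $R \ll C^{4\e} R_0$, as required.
\end{proof}

\end{document}
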